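\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On the derived invariance of local points on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ and $Y$ be K3 surfaces over a field $F$. We call them \emph{derived equivalent} when there is an $F$-linear exact equivalence $D^b(X)\simeq D^b(Y)$. Suppose that $F$ is a finite extension of $\QQ_p$ and that $\omega_X$ is a nonzero regular $2$-form on $X$. For a finite extension $L$ of $F$ we define the \emph{volume}
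\[
\mu_X(L)\coloneqq\int_{X(L)}|\omega_X|,
\]
using the normalized absolute value of $L$ and the Haar measure that gives $\cO_L$ mass $1$. The volume is positive exactly when $X(L)$ is nonempty.

In 2014 Hassett and Tschinkel \cite[Question 1]{HT17} ask whether the existence and the density of rational points on K3 surfaces are preserved by derived equivalence. This is a case of a question of Esnault; see \cite{AAFH}. For existence the answer is affirmative over finite fields \cite{LO} and over $\mathbb R$ \cite{HT17}, and the index is a derived invariant \cite{HT17}. Over $\CC((t))$ and over $p$-adic fields the results known to us impose conditions on the reduction of the surfaces \cite{HT17,HT23}, and Hassett and Tschinkel describe the mixed characteristic case as largely open. The analogous statement for twisted K3 surfaces is false over $\QQ_2$ \cite{ADPZ}. We show that no condition on the reduction is needed.

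\begin{theo}\label{padic}
Let $X$ and $Y$ be derived equivalent K3 surfaces over a finite extension $F$ of $\QQ_p$, where $p>5$. Then there are nonzero regular $2$-forms $\omega_X$ and $\omega_Y$, defined over $F$, such that $\mu_X(L)=\mu_Y(L)$ for all finite extensions $L$ of $F$. In particular $X(F)\neq\emptyset$ if and only if $Y(F)\neq\emptyset$.
\end{theo}

\begin{theo}\label{laurent}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $F=k((t))$, where $k$ is algebraically closed of characteristic $0$. Then $X(F)\neq\emptyset$ if and only if $Y(F)\neq\emptyset$.
\end{theo}

Over these fields the rational points of a K3 surface are Zariski dense as soon as there is one. So the theorems answer both parts of the question for them.

Our construction resembles a device of Kirschner \cite{Kir}. He uses the reflection in a $(-2)$-class to make one total space into a family in two ways, and the Torelli theorem to compare the fibers. The two families are not isomorphic, a failure that he relates to flops. We work with an invariant that cannot see flops. Reflections and the Torelli theorem first bring the equivalence into a standard form over $F$. The resulting isometry of Mukai lattices then makes one variety, up to birational equivalence, into a family in two ways: its fibers are Picard varieties of curves on $X$ in the first and of curves on $Y$ in the second. Integrating along both families shows that the $n$th symmetric powers of $X$ and $Y$ have equal volume for $n=dm^2+1$, where $d$ is fixed and $m\geq1$. The main step is to extrapolate this to $m=0$.

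Comparing birational varieties by $p$-adic integration is an idea of Batyrev \cite{Bat}. Integrating a Brauer class along abelian fibers by means of Tate duality is an idea of Groechenig, Wyss, and Ziegler \cite{GWZ}, which Carocci, Orecchia, and Wyss \cite{COW} apply to one-dimensional sheaves on surfaces.

\section{Construction of the families}\label{construction}

Let $X$ and $Y$ be derived equivalent K3 surfaces over a $p$-adic field $F$. The prime $p$ is arbitrary until we say otherwise. We fix $\omega_X$ and an embedding $\overline F\subseteq\CC$, and we write Mukai vectors as triples $(r,\ell,s)$. The following lemma is essentially contained in \cite[\S1.4]{HT17}.

\begin{lemm}\label{standard}
Let $H$ be an ample line bundle on $X$. There is a sheaf $\cE$ on $X\times Y$, flat over $Y$, whose geometric fibers $\cE_y$ are torsion free and Gieseker stable with respect to $H$, such that
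\[
\Psi\colon D^b(X)\to D^b(Y),\qquad
\Psi(G)=R\mathrm{pr}_{Y*}R\mathcal Hom(\cE,\mathrm{pr}_X^*G)[1],
\]
is an equivalence.
\end{lemm}

\begin{proof}
Let $\Phi\colon D^b(Y)\to D^b(X)$ be an equivalence. The Mukai vector $u=(r,\ell,s)$ of the image of a geometric point is isotropic and Galois invariant. The complex $P=\Phi(\cO_Y)$ is defined over $F$ and pairs with $u$ to $\pm1$.

We may compose $\Phi$ with shifts, with twists by line bundles on $X$, and with the spherical twist in $\cO_X$. The latter acts as the reflection $(r,\ell,s)\mapsto(-s,\ell,-r)$. If $r=0$, then $\ell^2=0$, and by the Hodge index theorem a twist by a power of $H$ achieves $s\neq0$. Hence we can assume $r>0$. The integers $r$, $s$, and $\ell\cdot c_1(P)$ have no common factor. After a twist by a power of $\det P$ we therefore have $\gcd(r,s)=1$.

Now all semistable sheaves with vector $u$ are stable, and their moduli space $Y_1$ is a K3 surface over $F$ \cite[Chapter 10]{K3book}. The existence of $P$ yields a universal sheaf over $F$ \cite[\S4.6]{HL}, and this sheaf induces an equivalence \cite[Chapter 16]{K3book}. It remains to see that $Y_1\cong Y$.

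The composite equivalence $D^b(Y_1)\simeq D^b(Y)$ fixes $(0,0,1)$. It thus induces a Hodge isometry $\psi$ of second cohomology groups whose $l$-adic realization is Galois equivariant. There are a unique sign and a unique element $\phi$ of the group generated by the reflections in $(-2)$-classes of $Y_\CC$ such that $\pm\phi\psi$ respects the ample cones. By uniqueness $\phi$ commutes with the Galois action. By the global Torelli theorem \cite[Theorem 7.5.3]{K3book} the isometry $\pm\phi\psi$ comes from a unique isomorphism. This isomorphism is defined over $\overline F$ and Galois invariant, so it descends to $F$.
\end{proof}

Recall that the moduli space of simple sheaves with vector $w$ on a K3 surface is smooth of dimension $w^2+2$. The Yoneda product, followed by the trace and the chosen $2$-form, defines a symplectic form on it \cite{Muk}.

\begin{lemm}\label{dense}
Let $D$ be a big and base point free divisor on a K3 surface $W$ over $\overline F$. In the moduli space of simple, pure, one-dimensional sheaves with first Chern class $D$, the line bundles on smooth curves are dense.
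\end{lemm}

\begin{proof}
Put $g=D^2/2+1$. The moduli space has pure dimension $2g$, and the Fitting support maps it to $|D|\cong\PP^g$. It suffices to show that the fibers are isotropic, for then every component dominates $|D|$.

Let $\mathcal G$ be a family of sheaves over a smooth affine variety $U$, all supported on one reduced curve $C$. Up to a constant, the induced $2$-form on $U$ is the component of $\mathrm{ch}_2(\mathcal G)$ in $H^2(W,\cO_W)\otimes H^0(U,\Omega^2_U)$ \cite[Chapter 10]{HL}. Hence it is additive in $\mathcal G$. By d\'evissage, and after shrinking $U$, we may assume that $\mathcal G$ is the direct image of a flat family on the normalization of $C$. The Yoneda product of two Kodaira--Spencer classes then factors through an $\Ext^2$ on a smooth curve, which is zero.
\end{proof}

Let $G$ be a pure one-dimensional sheaf on $X_{\overline F}$. For all $y$ we have $\Ext^2(\cE_y,G)=\Hom(G,\cE_y)^*=0$. So $\Psi(G)$ is locally a complex of vector bundles in degrees $-1$ and $0$. Suppose that
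\begin{equation}\label{orth}
R\Hom(\cE_y,G)=0
\end{equation}
for some $y$. Then the two bundles have equal rank and the map between them is injective. Therefore $\Psi(G)$ is a pure one-dimensional sheaf whose support misses $y$.

Such a $G$ exists for every $y\in Y(\overline F)$. Indeed, by the theorem of Mehta and Ramanathan \cite[\S7.2]{HL}, the sheaf $\cE_y$ restricts to a semistable vector bundle on a general curve $C$ in a large multiple of $|H|$. By a theorem of Faltings \cite{Fal}, every semistable bundle $E$ on $C$ satisfies $R\Hom(E,G)=0$ for some nonzero vector bundle $G$ on $C$.

Fix one such pair $(y,G)$. Let $w=(0,D,s)$ be the Mukai vector of $G$, and let $w'=(0,D',s')$ be that of $\Psi(G)$. Both are Galois invariant. Replacing $G$ by a direct sum of copies, we can assume that $D'$ is the class of a line bundle over $F$. The sheaves constructed for the other points of $Y$ have Mukai vectors proportional to $w$, because their first Chern classes are multiples of $H$ and they are orthogonal to a vector of positive rank. Thus every point of $Y$ is missed by an effective divisor proportional to $D'$. So $D'$ is nef, and $D'^2=D^2>0$. We put
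\[
d\coloneqq2D^2.
\]

Let $m\geq1$. The systems $|2mD|$ and $|2mD'|$ are base point free \cite[Chapter 2]{K3book}. Let $B$ and $B'$ be their open subsets of smooth curves. These curves are connected of \emph{odd} genus $g=dm^2+1$. Denote by
\[
f\colon M\to B,\qquad f'\colon M'\to B'
\]
the components of the relative Picard schemes that parametrize line bundles with Mukai vectors $2mw$ and $2mw'$, respectively.

The bundle $G^{\oplus 2m}$ deforms to a stable bundle on $C$ that still satisfies \eqref{orth}. Lemma~\ref{dense} on $X$ therefore shows that \eqref{orth} holds on a nonempty open subset of $M$. The equivalence $\Psi$ identifies this subset with an open subset of the moduli space of simple sheaves on $Y$, which meets $M'$ by Lemma~\ref{dense} on $Y$. In conclusion, $\Psi$ induces a birational map
\begin{equation}\label{birational}
M\dashrightarrow M'
\end{equation}
over $F$. It respects two further structures.

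First, a point of $M(F)$ is a simple sheaf over $\overline F$ that is isomorphic to its conjugates. The obstruction to descending it is a class $\ob\in\Br(F)=\QQ/\ZZ$, represented by a $2$-cocycle of scalars. This class depends locally constantly on the point. Since $\Psi$ is linear and defined over $F$, the map \eqref{birational} preserves $\ob$.

Second, we can choose $\omega_Y$, independently of $m$, so that \eqref{birational} preserves the symplectic forms up to sign. Indeed, transport the Serre duality pairings defined by $\omega_X$ along $\Psi$. They differ from the pairings defined by a given $2$-form on $Y$ by an automorphism of the identity functor. Such an automorphism acts by one and the same scalar on all line bundles, whence on all sheaves. Evaluating at $\cO_Y$ shows that the scalar lies in $F$, and we absorb it into $\omega_Y$.

\section{Computation of the volumes}

The exterior product of $n$ copies of $\omega_X$ descends to a volume form on the space of unordered $n$-tuples of distinct points of $X$. This form extends regularly to the Hilbert scheme $X^{[n]}$. Let $V_n(X)$ be the volume of $X^{[n]}(F)$. In particular $V_1(X)=\mu_X(F)$.

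\begin{lemm}\label{hilbert}
We have $V_g(X)=V_g(Y)$ for all $g=dm^2+1$ with $m\geq1$. The same holds over every finite extension of $F$, with the same $d$, $\omega_X$, and $\omega_Y$.
\end{lemm}

\begin{proof}
Let $M^e\to B$ be the relative Picard scheme of degree $e$. Its tangent space at a line bundle on $C$ is an extension of $H^0(C,\cO_C(C))$ by $H^1(C,\cO_C)$. The form $\omega_X$ identifies $\cO_C(C)$ with $\Omega^1_C$, so Serre duality trivializes the determinant of the tangent space. This defines a volume form $\eta_e$ on $M^e$. Up to sign it is the Pfaffian of the symplectic form. Locally on $B$ it is the product of a form on $B$ and a translation invariant relative form, neither of which depends on $e$.

A general $g$-tuple $x_1,\dots,x_g$ lies on a unique curve $C\in B$, and $\cO_C(\sum x_i)$ defines a birational map $X^{[g]}\dashrightarrow M^g$. The differential $\bigoplus T_{x_i}C\to H^1(C,\cO_C)$ of the Abel--Jacobi map is the transpose of the evaluation of $1$-forms at the $x_i$. Hence the two volume forms correspond up to sign, and $V_g(X)$ is the volume of $M^g(F)$.

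As $g$ is odd, we can write any $e$ as $ag+b(2g-2)$ with $a\neq0$. The dominant map $M^g\to M^e$ sending $\mathcal L$ to $\mathcal L^{a}\otimes(\Omega_C^1)^{b}$ pulls $\eta_e$ back to $a^g\eta_g$. So $\eta_e$ is regular on a smooth projective model of $M^e$. In particular $M^e(F)$ has finite volume, and we may apply Fubini's theorem to bounded functions on it.

Let $C\in B(F)$. The map $\ob\colon\Pic_C(F)\to\QQ/\ZZ$ is a homomorphism. Let $P$ be the period of $C$, that is, the order of the torsor $\Pic^1_C$. We use three results of Lichtenbaum \cite[Theorem 7 and its proof]{Lic}.
\begin{enumerate}
\item On $\Pic_C^0(F)$ the map $\ob$ is, up to sign, the Tate pairing with the class of $\Pic^1_C$. So it is nonzero when $P>1$.
\item The period $P$ divides $g-1$.
\item If $(g-1)/P$ is even, the index of $C$ equals $P$.
\end{enumerate}
If $P>1$, then $\exp(2\pi i\ob)$ integrates to zero over $\Pic^e_C(F)$ by (1), and $\Pic_C^g(F)$ is empty by (2). If $P=1$, then $C$ has index $1$ by (3). In that case $\ob$ vanishes and all $\Pic^e_C$ are trivial torsors. In both cases the integral of $\exp(2\pi i\ob)$ over $\Pic_C^e(F)$ equals the volume of $\Pic_C^g(F)$.

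Integrating along $f$, using \eqref{birational}, and integrating along $f'$, we obtain
\[
V_g(X)=\int_{M(F)}\exp(2\pi i\ob)=\int_{M'(F)}\exp(2\pi i\ob)=V_g(Y).
\]
The construction of Section~\ref{construction} commutes with extensions of $F$, which gives the last assertion.
\end{proof}

Next we compute all $V_n(X)$ at once. Let $\varpi$ be a uniformizer of $F$, and let $\FF_q$ be the residue field. By resolution of singularities for arithmetic threefolds \cite{CP,CJS}, combined with Chow's lemma and principalization, $X$ has a regular projective model $\cX$ over $\cO_F$ whose special fiber has strict normal crossings support. View $\omega_X$ as a rational section of the relative dualizing sheaf and write
\[
\dv(\varpi)=\sum N_iE_i,\qquad \dv(\omega_X)=\sum(\lambda_i-1)E_i.
\]
The $N_i$ may be divisible by $p$. For a nonempty set $I$ of indices put $E_I=\bigcap_{i\in I}E_i$, and let $E_I^\circ\subseteq E_I$ be the complement of the remaining components. For $k\in\ZZ_{>0}^I$ we abbreviate $\sum_{i\in I} k_iN_i$ to $k\cdot N$, and similarly for $\lambda$. By the trace formula there are integers $c_{I,\alpha}$, almost all zero, such that
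\begin{equation}\label{counts}
q^{-j}(q^j-1)^{|I|-1}\,\#E_I^\circ(\FF_{q^j})=\sum_{\alpha\in\CC^*}c_{I,\alpha}\alpha^j,\qquad\forall j\geq1.
\end{equation}

The following formula is of G\"ottsche type. A motivic counterpart is due to Pagano \cite{Pag}. To allow for wild ramification we adapt Serre's proof of his mass formula \cite{Ser}.

\begin{lemm}\label{product}
We have
\[
\sum_{n\geq0}V_n(X)T^n=\prod_{I}\prod_{k\in\ZZ_{>0}^I}\prod_\alpha\bigl(1-\alpha q^{-k\cdot\lambda}T^{k\cdot N}\bigr)^{-c_{I,\alpha}}.
\]
\end{lemm}

\begin{proof}
Sort the reduced subschemes of $X$ by their residue fields. A closed point with residue field $L$ contributes the measure $|\mathfrak d_L|\,|\omega_X|$, where $\mathfrak d_L$ is the discriminant of $L/F$. Indeed, each of its two coordinates contributes a factor $|\mathfrak d_L|^{1/2}$. Therefore
\[
\log\sum_nV_n(X)T^n=\sum_{L}\frac{|\mathfrak d_L|}{\#\Aut(L/F)}\,\mu_X(L)\,T^{[L:F]},
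\]
where $L$ runs through isomorphism classes of finite extensions. The terms of residue degree $j$ are $1/j$ times the totally ramified terms over the unramified extension of degree $j$, with $T^j$ in place of $T$.

In view of \eqref{counts} it suffices to prove the following. Fix $\xi\in E_I^\circ(\FF_q)$ and $k\in\ZZ_{>0}^I$, and put $e=k\cdot N$. For $L$ totally ramified of degree $e$, let $\nu(L)$ be the volume of the points of $X(L)$ that reduce to $\xi$ and meet each $E_i$, $i\in I$, with multiplicity $k_i$. Then
\begin{equation}\label{local}
\sum_L\frac{|\mathfrak d_L|}{\#\Aut(L/F)}\,\nu(L)=(q-1)^{|I|-1}q^{-1-k\cdot\lambda}.
\end{equation}

Let $\mathcal P\subseteq\cO_F^e$ be the set of Eisenstein polynomials of degree $e$, and put $L_P=F[u]/(P)$. The map that sends a uniformizer of $L$ to its minimal polynomial has Jacobian $|\mathfrak d_L|$ and fibers of size $\#\Aut(L/F)$ \cite{Ser}. The uniformizers have measure $(q-1)/q^2$. So the left-hand side of \eqref{local} equals
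\begin{equation}\label{eisenstein}
\frac{q^2}{q-1}\int_{\mathcal P}\nu(L_P)\,dP.
\end{equation}
If $\sum_{i\in I}N_i=1$, then $I=\{i\}$ and $\cX$ is smooth at $\xi$. In this case $\nu(L)=q^{-2-e(\lambda_i-1)}$, and \eqref{local} follows because $\mathcal P$ has measure $(q-1)q^{-e-1}$.

Suppose that $\sum_{i\in I}N_i\geq2$, so that all $k_i<e$. Renumber so that $I\subseteq\{1,2,3\}$. The completed local ring at $\xi$ is $\cO_F[[z_1,z_2,z_3]]/(\varpi-h)$, where $h$ is a unit times $\prod_{i\in I}z_i^{N_i}$. Up to a unit,
\[
\omega_X=\prod_{i\in I}z_i^{\lambda_i-1}\cdot\frac{dz_1\wedge dz_2\wedge dz_3}{dh}.
\]
Represent elements of $\cO_{L_P}$ by polynomials of degree $<e$ in $u$. Our conditions say that $z_i(u)\bmod\varpi$ has order $k_i$ for $i\in I$ and vanishes at $0$ for $i\notin I$. They define a set $\mathcal Z\subseteq\cO_F^{3e}$ that is independent of $P$ and has measure $(q-1)^{|I|}q^{-3-\sum k_i}$.

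Let $\rho(P,z)\in\cO_F^e$ be the remainder of the power series $\varpi-h(z(u))$ upon division by $P$. We compute the mass of $\{\rho=0\}\subseteq\mathcal P\times\mathcal Z$ for the measure $|dP\,dz/d\rho|$ in two ways. Projection to $\mathcal P$ gives
\[
q^{\sum k_i(\lambda_i-1)}\int_{\mathcal P}\nu(L_P)\,dP.
\]
On the other hand, let $z\in\mathcal Z$. The series $\varpi-h(z(u))$ has order $e$ modulo $\varpi$, and its constant term is congruent to $\varpi$ modulo $\varpi^2$. By Weierstrass preparation it equals $UP$ for a unit $U$ and a unique $P\in\mathcal P$. At this point $\partial\rho/\partial P$ is multiplication by $-U$ on $\cO_{L_P}$, whose determinant is a unit. So the projection to $\mathcal Z$ is a measure preserving bijection. Inserting the resulting value of the integral into \eqref{eisenstein} gives \eqref{local}.
\end{proof}

\section{Verification of the invariance properties}

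Let $\Omega$ be the completion of the field of complex Puiseux series in $t$, normed by $\log\|t\|=-1$. It is algebraically closed with residue field $\CC$. Let $\Gamma\subseteq\CC^*$ be the group of numbers with absolute value in $q^{\ZZ/2}$. By Deligne's theorem it contains the $\alpha$ that occur in \eqref{counts}. For $\gamma\in\Gamma$ put $\langle\gamma\rangle=\gamma\,t^{-\log_q|\gamma|}$, and define
\[
Z_X(T)\coloneqq\prod_{I,k,\alpha}\bigl(1-\langle\alpha q^{-k\cdot\lambda}\rangle T^{k\cdot N}\bigr)^{-c_{I,\alpha}}\in\Omega[[T]].
\]
Its $n$th coefficient is a Laurent polynomial in $t^{1/2}$ whose value at $t^{1/2}=1$ is $V_n(X)$.

The same product makes sense over the group ring $\ZZ[\Gamma]$. By Lemma~\ref{product}, the homomorphism $[\gamma]\mapsto\gamma^j$ turns its coefficients into the volumes over the unramified extension of degree $j$. These homomorphisms, for $j\geq1$, are jointly injective. Lemma~\ref{hilbert} therefore shows that $Z_X$ and $Z_Y$ have the same coefficient of $T^{dm^2+1}$ for all $m\geq1$.

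We say that $A=\sum A_nT^n\in\Omega[[T]]$ \emph{decays} when there is a radius $r_A\in(0,\infty)$ with the following properties: $A$ is the Taylor series of a meromorphic function on the disc $\|T\|<r_A$; all its poles have the form $ct^a$ with $c\in\CC^*$ and $a\in\QQ$; and its Gauss norm $\|A\|_r$ tends to $0$ as $r\to r_A$.

\begin{lemm}\label{extrapolate}
Suppose that $A$ and $B$ decay and that $A_{dm^2+1}=B_{dm^2+1}$ for all $m\geq1$. Then $A_1=B_1$.
\end{lemm}

\begin{proof}
Let $r<r_A$ not be the norm of a pole. Write $A=R+H$, where $R$ is the sum of the principal parts in $\|T\|<r$ and $H$ is holomorphic on the closed disc. On the circle $\|T\|=r$ the Laurent expansion of $R$ involves only negative powers. Hence $\|H\|_r\leq\|A\|_r$, and $\|H_n\|\leq\|A\|_r\,r^{-n}$.

The Taylor coefficients of the principal part at a pole $\rho$ have the form $P_\rho(n)\rho^{-n}$ for all $n\geq0$, with a polynomial $P_\rho$. Let $A_n^s$ be their sum over the poles of norm $s$. Letting $r\to r_A$ we find
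\begin{equation}\label{expansion}
A_n=\sum_{s<r_A}A_n^s,\qquad\forall n\geq0.
\end{equation}

Put $\mathcal N=\{dm^2+1\mid m\geq0\}$. We claim that
\begin{equation}\label{radiuswise}
A_{n}^s=B_{n}^s,\qquad\forall n\in\mathcal N,\ \forall s<\min(r_A,r_B).
\end{equation}
The proof will not use the condition on the Gauss norms. Fix $n_0\in\mathcal N$, and decompose $A-B=R+H$ as above for a radius $r<\min(r_A,r_B)$. Group the poles of $R$ into classes modulo roots of unity, with representatives $\rho_1,\dots,\rho_h$. Let $b$ be a common multiple of the orders of the roots of unity that occur as ratios of poles. For $n\equiv n_0\pmod b$ we have
\[
R_n=\sum_{i=1}^hQ_i(n)\rho_i^{\,n_0-n},\qquad Q_i(n)\coloneqq\sum_{\rho\sim\rho_i}P_\rho(n)\rho^{-n_0}.
\]
Infinitely many such $n$ lie in $\mathcal N\setminus\{1\}$. For these $R_n=-H_n$, so $\|R_n\|=O(r^{-n})$.

Assume that some $Q_i$ is nonzero. Let $J$ be the set of those $i$ with $Q_i\neq0$ for which $\|\rho_i\|$ is minimal. For $i\in J$ we have $\rho_i=c_it^a$ with a common exponent $a$. It follows that $\sum_{i\in J}Q_i(n)c_i^{\,n_0-n}$ tends to $0$ in $\Omega$ along an infinite sequence of $n$. Divide by a coefficient of largest norm of these $Q_i$ and pass to the residue field. We obtain a nonzero exponential polynomial over $\CC$ with infinitely many integral zeros, and no ratio of two of its distinct bases is a root of unity. This contradicts the Skolem--Mahler--Lech theorem. So all $Q_i$ vanish, and evaluation at $n_0$ proves \eqref{radiuswise}.

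If $r_A=r_B$, the lemma follows from \eqref{expansion} and \eqref{radiuswise}. Otherwise we may assume $r_A<r_B$. Let $R$ now be the sum of the principal parts of $B$ at its finitely many poles of norm $<r_A$. By \eqref{expansion} and \eqref{radiuswise} we have $A_n=R_n$ for all $n\in\mathcal N$. Thus the claim applies to the pair $R,B$ on the disc of radius $r_B$. As this disc contains all poles of $R$, we conclude that $B_1=\sum_{s<r_B}R_1^s=R_1=A_1$.
\end{proof}

To show that $Z_X$ decays we must see that its poles outweigh its zeros. This rests on an inequality for surfaces. We write $x_+=\max(x,0)$.

\begin{lemm}\label{surface}
Let $S$ be a smooth projective surface over an algebraically closed field. Let $\Delta$ be a $\QQ$-divisor with coefficients in $[0,1)$ such that $K_S+\Delta\equiv0$. Then $b_1(S)\leq2$ or $S$ is an abelian surface. Moreover, if $C$ is a curve of geometric genus $g$ that has coefficient $1-a$ in $\Delta$, then
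\begin{equation}\label{inequality}
\sum_{j\geq1}(1-ja)_+^2\;\geq\;2g\sum_{j\geq1}(\tfrac12-ja)_+^2.
\end{equation}
\end{lemm}

\begin{proof}
If $\Delta=0$, the first assertion follows from the classification of surfaces and the second is trivial. Otherwise $S$ has negative Kodaira dimension. Pushing $\Delta$ forward, we may assume that $S$ is $\PP^2$ or a $\PP^1$-bundle over a curve of genus $\gamma$. Only rational curves are contracted in this process.

If $\gamma\geq2$, then $\Delta^2=8(1-\gamma)<0$. So $\Delta$ has a component $\Sigma$ with $\Sigma^2<0$, which must dominate the base. But $(K_S+\Sigma)\cdot\Sigma\leq(K_S+\Delta)\cdot\Sigma=0$, a contradiction. Hence $b_1(S)\leq2$.

Pairing the terms $2j-1$ and $2j$ shows that the left-hand side of \eqref{inequality} is at least $8\sum_j(\frac12-ja)_+^2$. We may therefore assume $g\geq5$ and $x\coloneqq\frac12-a>0$. Put $c=\frac12+x$, the coefficient of $C$. We claim that
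\[
x\leq\tfrac16\qquad\text{and}\qquad g\leq1/x.
\]
On $\PP^2$ the degree of $C$ is at most $3/c<6$. So it is $5$, whence $g\leq6$ and $x\leq\frac1{10}$.

On a $\PP^1$-bundle let $\varphi$ be the class of a fiber, and choose a rational class $\xi$ with $\xi^2=0$ and $\xi\cdot\varphi=1$. Then $\Delta\equiv2\xi+(2-2\gamma)\varphi$. Write $C\equiv\kappa\xi+l\varphi$. Since $g\geq5$ and $c\kappa\leq2$, we have $\kappa\in\{2,3\}$. The inequality $(\Delta-cC)\cdot C\geq0$ reads
\[
l(c\kappa-1)\leq\kappa(1-\gamma).
\]
If $\gamma=1$, this gives $l\leq0$, and adjunction gives $g\leq1$. So $\gamma=0$ and $g\leq(\kappa-1)(l-1)$. For $\kappa=2$ we get $5\leq g\leq1/x-1$. For $\kappa=3$ we get $x\leq\frac16$ and $g\leq12/(1+6x)-2\leq1/x$. This proves the claim.

The right-hand side of \eqref{inequality} is now $2gx^2\leq2x\leq(\frac12+x)^2$, and the last number is the first term on the left.
\end{proof}

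\begin{lemm}\label{decay}
If $p>5$, then $Z_X$ decays.
\end{lemm}

\begin{proof}
Put $\tau=\min_i\lambda_i/N_i$ and $a_i=\lambda_i-\tau N_i\geq0$. Let $\log r=\tau-\eps$ with $\eps>0$. The monomial in the factor of $Z_X$ indexed by $(I,k,\alpha)$ has logarithmic Gauss norm
\[
\log_q|\alpha|-k\cdot a-\eps\,k\cdot N,
\]
which tends to $-\infty$ with $k$. So $Z_X$ is meromorphic on $\log\|T\|<\tau$, and its poles have the required form.

The variety $E_I$ is smooth and projective of dimension $3-|I|$. By the Weil conjectures, the $c_{I,\alpha}$ with $|\alpha|=q$ add up to its number of geometric components, and those with $|\alpha|=q^{1/2}$ add up to minus its first Betti number. All other $\alpha$ satisfy $|\alpha|\leq1$. Call the geometric components $S$ of the $E_I$ \emph{strata}. Then
\begin{equation}\label{norm}
-\log\|Z_X\|_r=\sum_S\sum_{k\in\ZZ_{>0}^I}\Bigl[(1-k\cdot a-\eps k\cdot N)_+-b_1(S)(\tfrac12-k\cdot a-\eps k\cdot N)_+\Bigr].
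\end{equation}
We must show that this tends to $+\infty$ as $\eps\to0$.

Let $z(S)$ be the number of $i\in I$ with $a_i=0$. Observe that
\[
\sum_{k\in\ZZ_{>0}^z}(y-\eps k\cdot N)_+=\frac{y_+^{z+1}}{(z+1)!\,N_1\cdots N_z}\,\eps^{-z}+o(\eps^{-z}),
\]
and that the $k_i$ with $a_i>0$ are bounded in the nonzero terms of \eqref{norm}. So $S$ contributes $c_S\eps^{-z(S)}+o(\eps^{-z(S)})$ for a constant $c_S$. Let $z\in\{1,2,3\}$ be the largest $z(S)$. It suffices to prove that the $c_S$ with $z(S)=z$ have positive sum. If $z=3$, these strata are points and each $c_S$ is positive.

For the other cases we pass to an unramified extension over which all strata are defined. We use two results of \cite[\S\S7 and 9]{BMP}, valid for $p>5$.
\begin{enumerate}
\item For a $\QQ$-factorial three-dimensional dlt pair, flat and projective over $\cO_F$, with pseudo-effective log canonical divisor, the minimal model program can be run and ends with a minimal model.
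\item If $(\cX',E')$ is a three-dimensional plt pair over $\cO_F$ and $E'$ is a prime divisor, then $E'$ is normal.
\end{enumerate}
We have $K_\cX+\sum E_i\sim_\QQ A\coloneqq\sum a_iE_i\geq0$. So (1) yields a $\QQ$-factorial dlt pair $(\cX',E')$, where $E'$ is the reduced special fiber, on which the transform $A'$ of $A$ is nef. The generic fiber is still $X$. Being nef, effective, and vertical, $A'$ equals $c\dv(\varpi)$ with $c\geq0$. On a common resolution the pullback of $A$ is at least that of $A'$. Since some $a_i$ vanishes, $c=0$. Thus, with canonical divisors defined by $\omega_X$,
\[
K_\cX+\sum(1-a_i)E_i=\tau\dv(\varpi),\qquad K_{\cX'}+E'=\tau\dv(\varpi).
\]
The two pairs are therefore crepant birational and have the same log canonical places. We refer to \cite[Chapters 2 and 4]{Kol} for these notions and for adjunction.

Suppose that $z=2$. Let $C\subseteq E_i\cap E_j$ be a one-dimensional stratum with $a_i=a_j=0$. The infinitely many monomial divisors over $C$ are log canonical places, each birationally ruled over $C$. One of them is exceptional over $\cX'$. As $(\cX',E')$ is dlt, this divisor is monomial over a point or a curve $C'$ at whose generic point $E'$ has normal crossings. In the first case it is rational. In the second case it is birationally ruled over $C'$, and adjunction shows that $C'$ has geometric genus at most $1$. Either way $b_1(C)\leq2$, so
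\[
c_C=\frac{1-b_1(C)/8}{6N_iN_j}>0.
\]
Points contribute nonnegatively, which settles this case.

Suppose that $z=1$. Then there are only finitely many log canonical places, so no two components of $E'$ meet. The special fiber being connected, $E'$ is prime and $(\cX',E')$ is plt. Hence exactly one component $E=E_0$ has $a_0=0$, and it is birational to the normal surface $E'$. By adjunction the pair $(E,\sum_{i\neq0}(1-a_i)E_i|_E)$ is crepant birational to $E'$ with its different, which is effective. On the minimal resolution $\widetilde E$ of $E'_{\overline\FF_q}$ we thus obtain a divisor $\Delta$ as in Lemma~\ref{surface}. A curve $C\subseteq E\cap E_i$ of positive genus is not contracted by a birational map of smooth surfaces, so it appears on $\widetilde E$ with coefficient $1-a_i$. Now \eqref{inequality} says precisely that $c_C\geq0$. Rational curves and points also contribute nonnegatively. Finally,
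\[
c_E=\frac{1-b_1(E)/4}{2N_0},
\]
which is positive unless $\widetilde E$ is an abelian surface.

In that event $\widetilde E=E'_{\overline\FF_q}$, because an abelian surface contains no negative curves. Let $l\neq p$ be a prime, and let $F^{\mathrm{nr}}$ be the maximal unramified extension of $F$. Proper base change and the normality of $\cX'$ give an injection
\[
(\ZZ/l)^4\cong H^1(E'_{\overline\FF_q},\ZZ/l)\hookrightarrow H^1(X_{F^{\mathrm{nr}}},\ZZ/l).
\]
Since $X_{\overline F}$ is simply connected, the target is $H^1(F^{\mathrm{nr}},\ZZ/l)\cong\ZZ/l$. This is a contradiction.
\end{proof}

Let $p>5$. By Lemma~\ref{decay} both $Z_X$ and $Z_Y$ decay, so by Lemma~\ref{extrapolate} their coefficients of $T$ agree. Setting $t^{1/2}=1$ gives $\mu_X(F)=\mu_Y(F)$. By the last assertion of Lemma~\ref{hilbert}, the argument applies with the same forms over every finite extension of $F$. This proves Theorem~\ref{padic}.

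Now let $X$ and $Y$ be as in Theorem~\ref{laurent}. The surfaces, a Fourier--Mukai kernel, an inverse kernel, and the isomorphisms of their convolutions with the diagonals are all defined over a finitely generated $\QQ$-algebra $R\subseteq k((t))$. We obtain two families of K3 surfaces over $R$ whose fibers at every field-valued point are derived equivalent. Consider the following property of a field $K$ of characteristic $0$:
\begin{quote}
For every homomorphism $R\to K$, the fiber of the first family has a $K$-point if and only if the fiber of the second family has one.
\end{quote}
This is a first-order sentence in the language of rings. By Theorem~\ref{padic} it holds in $\QQ_p^{\mathrm{nr}}$ for all $p>5$, since that field is a union of finite extensions of $\QQ_p$. So it holds in a nonprincipal ultraproduct of these fields. The ultraproduct is henselian, its residue field is algebraically closed of characteristic $0$, and its value group is elementarily equivalent to $\ZZ$. By the theorem of Ax, Kochen, and Ershov \cite{AK} it is elementarily equivalent to $k((t))$. Theorem~\ref{laurent} follows.

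\section{Closing remarks}

Together with the real case \cite{HT17}, Theorem~\ref{padic} shows that derived equivalent K3 surfaces over a number field are locally soluble at the same places, except possibly at places above $2$, $3$, and $5$.

We have not proved Theorem~\ref{padic} for these three primes. The restriction enters only through the two results of \cite{BMP} quoted in the proof of Lemma~\ref{decay}. In particular Lemmas~\ref{hilbert} and~\ref{product} hold for all $p$, and so does the theorem whenever the sum \eqref{norm} tends to $+\infty$ for both surfaces.

\end{document}
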